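\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\D}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\div}{\mathop{\mathrm{div}}\nolimits}

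\begin{document}

\title{Nonlinear instability of Rayleigh-stable differential rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Near one of its streamlines, a columnar vortex reduces to a plane Couette
flow in a rotating frame. When Rayleigh's criterion holds, this flow is
linearly stable in three dimensions, and nonlinearly stable under planar
and under axisymmetric perturbations. We prove that, in the shearing box,
it is nevertheless nonlinearly unstable for the three-dimensional Euler
equations: smooth perturbations that are arbitrarily small in
$C^{1,\alpha}$ reach a fixed kinetic energy while remaining smooth. The
result holds for every Rayleigh-stable rotation rate, including the
Keplerian one, and persists for small viscosity. It follows from the
existence of a nontrivial solution that converges to the laminar flow at an
algebraic rate as $t\to-\infty$. This solution is an infinite cascade of
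shearing waves, each created as a nonlinear echo of weaker and much older
ones.
\end{abstract}

\section{Introduction}\label{sec1}

A fluid in differential rotation stores kinetic energy, and it is an old
problem to decide whether small disturbances can release it. Two mechanisms
are well understood. Axisymmetric perturbations grow if the angular
momentum decreases outwards \cite{Ra}, and planar perturbations may grow if
the vorticity is not monotone. For perturbations without symmetry, the
linear theory was initiated by Kelvin \cite{Ke1} and pursued by Howard and
Gupta \cite{HG}. Gallay and Smets \cite{GS1,GS2} proved that a large class
of columnar vortices, which contains the Lamb-Oseen vortex, has no
exponentially growing mode at all. As they point out, this does not settle
the nonlinear problem, and Arnold's energy method \cite{Ar} is of no help
in three dimensions \cite{Ro}.

The following question therefore remains: {\em if a differentially rotating
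ideal fluid passes all the linear tests, is it stable?} The same question
has been debated for decades in astrophysics, because Keplerian discs
satisfy Rayleigh's criterion \cite{BHS,CZTL,LL,JBSG}. We answer it in the
negative for the standard local model of such flows, which keeps the
rotation and the shear but neglects the curvature of the streamlines.

\subsection{The local model}\label{subsec11}

Consider a columnar vortex with angular velocity $\Omega(r)$, and a radius
$r_0$ where the shear rate $S=-r_0\Omega'(r_0)$ is positive. In the frame
rotating at speed $\Omega(r_0)$, let $x,y,z$ be Cartesian coordinates along
$-e_\theta$, $e_r$, $e_z$, and take $1/S$ as the unit of time. At scales
much smaller than $r_0$ the vortex becomes the Couette flow $ye_x$, which is
an exact solution of the Euler equations with Coriolis parameter
$f=2\Omega(r_0)/S$. The velocity field $ye_x+v$ solves these equations if
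\begin{equation}\label{eq:Euler}
  \partial_t v+y\partial_x v+(v\cdot\nabla)v-Wv_y\,e_x+fv_x\,e_y
  \,=\,-\nabla p\,,\qquad \div v\,=\,0\,.
\end{equation}
Here subscripts denote components, and $W=f-1$ is the absolute vorticity of
the laminar flow. Our only hypothesis is Rayleigh's stability condition
\begin{equation}\label{eq:Rayleigh}
  \Phi\,:=\,fW\,>\,0\,.
\end{equation}
For the Lamb-Oseen vortex, $f$ takes every value in $(1,\infty)$ as $r_0$
varies. Keplerian rotation, where $\Omega=r^{-3/2}$, corresponds to
$f=4/3$.

We work in the {\em shearing box} \cite{GL,HGB}: both $v$ and $p$ are
$2\pi$-periodic functions of the variables $(x-ty,y,z)$. Such functions
will be called shear-periodic. At integer times they are periodic in the
usual sense. All norms are taken over one cell.

\begin{rem}\label{rem:stable}
Under \eqref{eq:Rayleigh}, the estimate
$\sup_t\|v(t)\|_{L^2}\le C\|v(0)\|_{H^1}$ holds for all solutions of the
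linearized equation. It also holds for all smooth solutions of the
nonlinear equation that are independent of $z$ (planar) or of $x$
(axisymmetric). These known facts are recalled in Section~\ref{subsec62}.
\end{rem}

\subsection{Statement of the results}\label{subsec12}

Our main result says that stability is lost for the full equation, even if
the initial perturbation is measured in a much stronger norm.

\begin{thm}\label{thm:main1}
Assume \eqref{eq:Rayleigh} and let $0<\alpha<1$. There exists $\delta_*>0$
with the following property. For any $\eps>0$, there are a smooth periodic
divergence-free field $v_0$ and a time $T>0$ such that the solution of
\eqref{eq:Euler} with initial data $v_0$ is smooth on $[0,T]$ and
\[
  \|v_0\|_{C^{1,\alpha}}\,\le\,\eps\,,\qquad \|v(T)\|_{L^2}\,\ge\,\delta_*\,.
\]
The conclusion persists, with the same $\delta_*$, $v_0$ and $T$, if a term
$\nu\Delta v$ with $0<\nu\le\nu_0(\eps)$ is added to the right-hand side of
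\eqref{eq:Euler}.
\end{thm}

This is a consequence of the next statement. Although there is no unstable
spectrum, there is an unstable orbit.

\begin{thm}\label{thm:main2}
Assume \eqref{eq:Rayleigh} and let $1<1+\alpha<\beta<2$. There exist
$T_0>0$ and a shear-periodic solution $v\in C((-\infty,-T_0];C^{1,\alpha})$
of \eqref{eq:Euler}, not identically zero, such that
\[
  \|v(t)\|_{L^\infty}\,\le\,C|t|^{-\beta}\,,\qquad
  \|v(t)\|_{C^{1,\alpha}}\,\le\,C|t|^{1+\alpha-\beta}\,,\qquad t\le-T_0\,.
\]
\end{thm}

\begin{rem}\label{rem:norms}
The choice of norms is essential. Growth of the {\em vorticity} is a linear
effect, present in any three-dimensional shear flow \cite{Yu}.
Amplification of the energy for data that are small only in $L^2$ is also a
linear effect \cite{Orr}. By Remark~\ref{rem:stable}, the instability of
Theorem~\ref{thm:main1} is both nonlinear and three-dimensional. It
involves no external force, no wall, and no weak solution.
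\end{rem}

\begin{rem}\label{rem:limits}
Equation \eqref{eq:Euler} is invariant under
$v\mapsto\ell v(t,\cdot/\ell)$. The results thus hold in any box with
commensurable sides, and the final velocity is a fixed fraction of the
velocity difference across the box. This fraction is small, and we prove
nothing about sustained turbulence. Nor do we treat data that are small in
$C^2$ or in higher norms. Finally, our theorems concern the local model.
Whether the Lamb-Oseen vortex itself is unstable in the same sense is not
decided here.
\end{rem}

\subsection{Previous results and perspectives}\label{subsec13}

The linearization of \eqref{eq:Euler} is solved by Kelvin's shearing waves
\cite{Ke2}, see \cite{BH} for the Keplerian case. Such a wave grows until
its crests are perpendicular to the flow, as observed by Orr \cite{Orr},
and stops growing afterwards. It has long been proposed that the
nonlinearity could turn spent waves into growing ones and so close a
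feedback loop \cite{TTRD,CZTL,Li}. Simulations find a subcritical
transition when $\Phi$ is small, at Reynolds numbers that increase very
quickly with $\Phi$ \cite{LL}. In the Keplerian regime, no transition was
seen in the simulations of \cite{BHS} or in the experiments of \cite{JBSG}.
This is compatible with Theorem~\ref{thm:main1}, where $\nu_0$ is extremely
small.

On the mathematical side, the viscous flow is stable under perturbations
smaller than a power of $\nu$ \cite{CDW}. For the closely related
stratified Couette flow in two dimensions, small Gevrey perturbations are
controlled over a long but finite time in \cite{BBCD}. For vortex columns,
asymptotic linear stability is studied in \cite{MRZ}, and nonlinear
instability is proved in \cite{AO} when an axial flow creates growing
modes. We know of no earlier proof that an inviscid flow satisfying
\eqref{eq:Rayleigh} is unstable in the sense of Theorem~\ref{thm:main1}.

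The elementary interaction we use is the hydrodynamic {\em echo}
\cite{VMW}. Chains of echoes are the main obstacle to inviscid damping
\cite{BM}, and they were used in \cite{Be,DM,DZ} to produce large growth of
high norms. In those works the chain is driven by a background wave that is
present from the start. The new point here is that a three-dimensional
echo can create a wave {\em stronger} than the one that drives it, so that
the process can be repeated. The idea of a solution generated by an
infinite sequence of scales, each creating the next, appears in a different
setting in \cite{CP}.

The exponents that govern our construction are the roots of the indicial
equation found in \cite{GS1} at the critical layer of a vortex. We expect
the same mechanism to operate in curved geometry, but a proof would require
a much finer linear theory for vortex columns than the one in
\cite{GS1,GS2}.

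\subsection{Organization of the paper}\label{subsec14}

The mechanism is roughly as follows. Two shearing waves of amplitudes $B_1$
and $B_2$, which peak at times separated by $T$, create a third one of
amplitude $T^2B_1B_2$. A wave of amplitude $T^{\kappa-2}$ that peaks at
time $-T$, which we call a {\em pump}, therefore multiplies suitable
signals by $T^\kappa$. We place pumps at times $-T_j$, where
$T_{j+1}\approx T_j^{1+\delta}$ and $0<\delta\ll\kappa\ll1$. Each pump is
produced by an older one from a weaker signal, and so is that signal. Pumps
amplify errors as well, so the construction cannot end with a stability
estimate. Instead, every dangerous error is canceled by a further signal
sent from the past.

In Section~\ref{sec2} we write \eqref{eq:Euler} in variables where no
derivative in $y$ is lost. In Section~\ref{sec3} we reduce the problem to
an equation for the peak amplitudes of the waves. The quadratic part of
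that equation is computed in Section~\ref{sec4}, and the equation is solved
in Section~\ref{sec5}. Some elementary facts on shearing waves are proved
in the appendix.

\section{Formulation of the problem}\label{sec2}

\subsection{Material surfaces and Clebsch variables}\label{subsec21}

We describe the flow by the displacement $h$ of the material surfaces that
are planes $y=\mathrm{const}$ in the laminar state. Let
$X(x,y,z)=(x,y+h,z)$ and $u=v\circ X$. We write
\[
  D=\partial_t+y\partial_x\,,\qquad \nabla'=(\partial_x,\partial_z)\,,\qquad
  u'=(u_x,u_z)\,,\qquad a=(u_x+h,u_z)\,,
\]
and we consider the following system for $u$ and three scalars
$h,\chi,\phi$:
\begin{gather}
  Dh+a\cdot\nabla'h\,=\,u_y\,,\qquad D\chi+a\cdot\nabla'\chi\,=\,Wa_x\,,
  \label{eq:evol}\\
  u+u_y\nabla h\,=\,\nabla\phi+Wh\,e_x-\chi e_y\,,\qquad
  \div u\,=\,\partial_yu'\cdot\nabla'h-\partial_yh\,\nabla'\!\cdot u'\,.
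  \label{eq:ell}
\end{gather}

\begin{lem}\label{lem:Clebsch}
Consider a shear-periodic solution of \eqref{eq:evol}, \eqref{eq:ell} such
that $h,u\in C_tC^{1,\alpha}$, $\phi\in C_tC^1$, $|\nabla h|\le1/2$, and
$\chi,\nabla'\chi$ are continuous. Then $v=u\circ X^{-1}$ is a
shear-periodic solution of \eqref{eq:Euler}.
\end{lem}

\begin{proof}
By the chain rule, the second relation in \eqref{eq:ell} means that
$\div v=0$. In the rest of the proof we regard $h,\chi,\phi$ as functions
of the physical point, and we set $Y=y-h$, $U=ye_x+v$, and
$D_U=\partial_t+U\cdot\nabla$. The other equations become
\[
  D_UY=0\,,\quad D_Uh=v_y\,,\quad D_U\chi=W(v_x+h)\,,\qquad
  v^\flat=\D\phi+Wh\dd x-\chi\dd Y\,,
\]
where $v^\flat$ is the one-form associated with $v$. We apply to the last
identity the operator $\partial_t+L_U$, where $L_U$ is the Lie derivative.
This is legitimate in the sense of distributions, since the forms are
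continuous and the flow of $U$ is $C^1$. We find
\begin{align*}
  (D_Uv)^\flat+v_x\dd y+\tfrac12\D|v|^2
  \,&=\,\D D_U\phi+Wv_y\dd x+Wh\dd(y+v_x)-W(v_x+h)\dd(y-h)\\
  \,&=\,Wv_y\dd x-Wv_x\dd y+\D\bigl(D_U\phi+Whv_x+\tfrac12Wh^2\bigr)\,.
\end{align*}
As $W+1=f$, this is \eqref{eq:Euler} with a shear-periodic pressure.
\end{proof}

From now on $h,\chi,u$ are real and {\em odd} under
$(x,y,z)\mapsto-(x,y,z)$, and $\phi$ is even. The equations respect this
symmetry.

\subsection{Fourier variables}\label{subsec22}

We expand all functions in the waves $e^{i(m(x-ty)+\eta y+kz)}$, indexed by
$n=(m,\eta,k)\in\Z^3\setminus\{0\}$. The operator $D$ acts on the
coefficients as $\D/\D t$. We denote
\[
  \xi=\eta-mt\,,\qquad \kk=(m,\xi,k)\,,\qquad K=(m^2+k^2)^{1/2}\,,\qquad
  b=K/|\kk|\,.
\]
Quantities attached to modes $n_1,n_2$ carry the index $1$ or $2$. If $\bP$
is the Leray projector, then \eqref{eq:ell} holds for some $\phi$ if and
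only if
\begin{equation}\label{eq:u}
  u\,=\,V+\cM(h,u)\,,\qquad V\,=\,\bP(Wh\,e_x-\chi e_y)\,,
\end{equation}
where
\[
  \cM(h,u)\,=\,-\bP(u_y\nabla h)+\nabla\Delta^{-1}\bigl(\partial_yu'\cdot
  \nabla'h-\partial_yh\,\nabla'\!\cdot u'\bigr)\,.
\]
For $K\ne0$ we replace $\chi_n$ by $\zeta_n=-\chi_n-Wm\xi K^{-2}h_n$. In
each such mode we have
\begin{equation}\label{eq:V}
  V_y=b^2\zeta\,,\qquad V_x=\frac{Wk^2h-m\xi V_y}{K^2}\,,\qquad
  V_z=-\frac{Wmkh+k\xi V_y}{K^2}\,,
\end{equation}
and \eqref{eq:evol} becomes
\begin{equation}\label{eq:Z}
  \dot h\,=\,b^2\zeta+F^h\,,\qquad
  \dot\zeta\,=\,-\Phi\,\frac{k^2}{K^2}\,h+F^\zeta\,,
\end{equation}
with
\begin{equation}\label{eq:F}
  F^h=\cM_y-a\cdot\nabla'h\,,\qquad F^\chi=W\cM_x-a\cdot\nabla'\chi\,,\qquad
  F^\zeta=-F^\chi-Wm\xi K^{-2}F^h\,.
\end{equation}
Our unknown is $Z_n=(h_n,\zeta_n)$, and the force is
$F_n=(F_n^h,F_n^\zeta)$. Both are measured in the norm
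\[
  |Z_n|\,=\,|h_n|+b\,|\zeta_n|\,.
\]
The coefficients $\chi_n$ with $K=0$ appear neither in $V$ nor in $F$. For
these modes we set $\zeta_n=F_n^\zeta=0$ and keep only the equation
$\dot h=F^h$. The missing coefficients will be recovered at the end by
integrating \eqref{eq:evol}. For all modes,
\[
  |V_n|\lesssim|Z_n|\,,\qquad K|\chi_n|\lesssim|\kk||Z_n|\,.
\]

\begin{lem}\label{lem:symbol}
One has
\begin{align*}
  |\cM(h,u)_n|\,&\lesssim\sum_{n_1+n_2=n}|\kk_i|\,|Z_{n_1}||u_{n_2}|\,,\\
  |F_n|\,&\lesssim\sum_{n_1+n_2=n}\bigl(K+K_i+b|\kk_i|\bigr)\,|Z_{n_1}|
  \bigl(|u_{n_2}|+|Z_{n_2}|\bigr)\,,
\end{align*}
where the index $i\in\{1,2\}$ can be chosen freely in each term.
\end{lem}

\begin{proof}
The symbols of both parts of $\cM$ are bounded by
$|\kk_1\times\kk_2|/|\kk|=|\kk_i\times\kk|/|\kk|$. This is at most
$|\kk_i|$, and also at most $K_i+b|\kk_i|$. For the transport terms we use
$|F_n|\lesssim|F^h_n|+b|F^\chi_n|$, together with $K_1\le K+K_i$ and
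$b|\kk_1|\le K+b|\kk_i|$.
\end{proof}

\subsection{Shearing waves}\label{subsec23}

Let $G_n(t,t')$ be the propagator of \eqref{eq:Z} with $F=0$. If $m=0$ it
is bounded, because $(\sqrt\Phi\,h,b\zeta)$ rotates at the constant speed
$\sqrt\Phi\,b$. Since $G_{-n}=G_n$, it remains to consider $m>0$. We
introduce the {\em Orr time}, the {\em slope}, and a rescaled time:
\[
  t_n=\frac\eta m\,,\qquad s=\frac km\,,\qquad \tau=\frac mK\,(t-t_n)\,.
\]
Then $b^{-1}=\jb\tau:=(1+\tau^2)^{1/2}$, and the free equation reads
\begin{equation}\label{eq:Legendre}
  \partial_\tau\bigl((1+\tau^2)\partial_\tau h\bigr)+\Phi s^2h\,=\,0\,,
  \qquad \zeta=\frac mK\,(1+\tau^2)\partial_\tau h\,.
\end{equation}
Its exponents at infinity are $-d$ and $d-1$, where
\[
  d\,=\,d(s)\,=\,\tfrac12-\bigl(\tfrac14-\Phi s^2\bigr)^{1/2}\,,\qquad
  d(1-d)=\Phi s^2\,.
\]
The Wronskian $[Z,Z']=h\zeta'-\zeta h'$ of two free solutions is constant,
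and $|[Z,Z']|\le\jb\tau|Z||Z'|$. The next lemma is proved in
Section~\ref{subsec61}.

\begin{lem}\label{lem:waves}
There exist $\bar s,\theta\in(0,1)$, depending only on $f$, such that
$d(\bar s)\le1/4$ and the following holds uniformly for $m>0$.\\[1mm]
1) If $t'\le t$, and $\tau_-=\min(\tau,0)$, then
\[
  |G_n(t,t')|\lesssim\frac{\jb{\tau'_-}}{\jb{\tau_-}}\,,\qquad
  \hbox{and}\qquad
  |G_n(t,t')|\lesssim\Bigl(\frac{\jb{\tau'_-}}{\jb{\tau_-}}\Bigr)^{1-\theta}
  \quad\hbox{if }|s|>\bar s\,.
\]
2) If $|s|\le\bar s$, there is a real free solution $E_n$, with first
component $H(\tau)$, such that $|E_n|\lesssim\jb\tau^{d-1}$ for $\tau\le0$
and $|E_n|\lesssim\jb\tau^{-d}$ for all $\tau$. For $\tau\ge1$,
\begin{equation}\label{eq:Hasym}
  H=H_\infty\tau^{-d}+\cO(\tau^{-1/2})\,,\qquad
  \tau H'=-dH+\cO(\tau^{-1/2})\,,\qquad 1\le H_\infty\le4\,.
\end{equation}
The solution $\tilde E_n$ with first component $H(-\tau)$ satisfies
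$[\tilde E_n,E_n]\approx1$.
\end{lem}

We set $E_{-n}=E_n$ and $\tilde E_{-n}=\tilde E_n$. By symmetry, all
estimates below need only be checked for $m\ge0$.

\section{Reduction to an amplitude equation}\label{sec3}

\subsection{Parameters and function spaces}\label{subsec31}

Let $c=\min(\theta/2,1/10)$. We fix a large integer $M$ and define
\begin{equation}\label{eq:param}
  d_0=d(1/M)\,,\qquad \kappa=20d_0\,,\qquad \delta=\kappa/100\,,\qquad
  A=2-2\kappa\,.
\end{equation}
We require that $6/M\le\bar s$, $\kappa\le c/40$ and $A\ge\beta$. One more
lower bound on $M$, depending only on $f$, appears in
Lemma~\ref{lem:lower}. A small number $\eps_0$ is chosen in
Section~\ref{sec5}, and the large integer $T_0$ is chosen last. Implicit
constants may depend on $f$ and $M$, but not on $\eps_0$ or $T_0$.

For $t\le-1$ we introduce the weights
\[
  \sigma(t)=2-|t|^{-2\kappa}\,,\qquad \Lambda_n(t)=|\eta|+(1+K)|t|\,,\qquad
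  w_n(t)=e^{\sigma(t)K}\Lambda_n(t)^A\,,
\]
which are all decreasing in $t$. For measurable families defined on
$(-\infty,-T_0]$, we set
\[
  \|Z\|_r=\sum_n\sup_t\,|t|^rw_n(t)|Z_n(t)|\,,\qquad
  \|F\|_r^*=\sum_n\sup_t\frac{|t|^{A+r}w_n(t)|F_n(t)|}{1+K+b|t|}\,.
\]
The first norm is also used for $u$.

If $n=n_1+n_2$, choose $i$ so that
$\Lambda_i=\min(\Lambda_1,\Lambda_2)$. Then
\begin{equation}\label{eq:product}
  w_n\le4w_1w_2\Lambda_i^{-A}\,,\qquad \Lambda_i\ge|t|\,,\qquad
  |\kk_i|\le2\Lambda_i\,,\qquad K_i\le\Lambda_i/|t|\,.
\end{equation}
Lemma~\ref{lem:symbol} thus gives
$\|\cM(h,u)\|_{A-1}\lesssim\|Z\|_0\|u\|_0$. If $\|Z\|_0\lesssim1$ and $T_0$
is large, \eqref{eq:u} is solved by a Neumann series, and \eqref{eq:F}
defines a map
\[
  F\,=\,\cN(Z)\,=\,\cN_2(Z,Z)+\cN_3(Z)\,.
\]
Here $\cN_2$ is the symmetric bilinear map obtained by replacing $u$ with
$V$. By \eqref{eq:product} and Lemma~\ref{lem:symbol} again,
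\begin{equation}\label{eq:Nbounds}
  \|\cN_2(Z,Z')\|^*_{r+r'}\lesssim\|Z\|_r\|Z'\|_{r'}\,,\qquad
  \|\cN_3(Z)-\cN_3(Z')\|^*_{1/2}\lesssim\|Z-Z'\|_0\,,
\end{equation}
the second bound being valid on bounded sets. Our goal is to find a nonzero
solution of
\begin{equation}\label{eq:fixed}
  Z\,=\,G\cN(Z)\,,\qquad\hbox{where}\quad
  (GF)_n(t)=\int_{-\infty}^tG_n(t,t')F_n(t')\dd t'\,.
\end{equation}

\subsection{The forced linear equation}\label{subsec32}

The map $G\cN$ fails to be a contraction by a small power of $|t|$. Apart
from the modes with $m=0$, this is due only to the set
\[
  \cI\,=\,\bigl\{n\,\big|\,m\ne0\,,~|s|\le\bar s\,,~t_n\le-T_0/2\,,~
  K\le|t_n|^c\bigr\}\,,
\]
and to one scalar quantity for each $n\in\cI$. For these modes
$K\approx|m|$ and $|t_n|\le|\eta|\le|t_n|^{1+c}$. We put
$t_n^-=t_n-|t_n|^{1/2}$, we extend $F$ by zero for $t>-T_0$, and we define
\begin{equation}\label{eq:Pi}
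  (\Pi F)_n=\frac1{[\tilde E_n,E_n]}\int_{-\infty}^{t_n^-}
  [\tilde E_n,F_n]\dd t\,,\qquad
  (\cE B)_n(t)=B_nE_n(t)\,\mathbf 1_{t\ge t_n^-}\,,\qquad n\in\cI\,.
\end{equation}
For $n\notin\cI$ we set $(\cE B)_n=0$. In accordance with our symmetry, the
amplitudes $B_n$ are purely imaginary and $B_{-n}=-B_n$. We measure them
in the norms
\[
  |B|_\mu\,=\,\sum_{n\in\cI}e^{\sigma(t_n)K}|\eta|^\mu|B_n|\,.
\]
Since $K(\sigma(t_n^-)-\sigma(t_n))\lesssim1$, we have
$\|\cE B\|_0\lesssim|B|_A$. Finally, let $G^\flat=G-\cE\Pi$, and let the
subscripts $0$ and $\ne$ denote the restrictions to the modes with $m=0$
and $m\ne0$.

\begin{prop}\label{prop:linear}
For $r\ge0$ one has
\[
  \|G^\flat F_{\ne}\|_{r+c-6\kappa}+\|GF_0\|_{r-2\kappa}
  +\sum_{n\in\cI}|t_n|^{r-6\kappa}e^{\sigma(t_n)K}|\eta|^A|(\Pi F)_n|
  \,\lesssim\,\|F\|_r^*\,.
\]
\end{prop}

\begin{proof}
It is enough to treat one mode. Since only times with $|t'|\ge|t|$
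contribute at time $t$, we can take $r=0$. We thus assume that
$w_n|F_n|\le(1+K+b|t|)|t|^{-A}$, and we write $Z=GF$. As
$|\dot\sigma|=2\kappa|t|^{-1-2\kappa}$,
\begin{equation}\label{eq:basic}
  \int_{-\infty}^t(1+K)|t'|^{-A}e^{-K(\sigma(t')-\sigma(t))}\dd t'
  \,\lesssim\,|t|^{4\kappa-1}\,.
\end{equation}
This settles the case $K=0$. If $m=0$ and $K\neq0$, the remaining
contribution to $w_n|Z_n|$ is bounded by
\[
  b\int_{-\infty}^t|t'|^{1-A}\Bigl(\frac{\Lambda_n(t)}{\Lambda_n(t')}
  \Bigr)^A\dd t'\,\lesssim\,b\Bigl(|t|+\frac{|\eta|}K\Bigr)^{2\kappa}
  \,\lesssim\,|t|^{2\kappa}\,.
\]
We now assume that $m>0$.

\smallskip\noindent{\bf Step 1:} $t\le2t_n$. For $t'\le t$ we have
$t_n-t'\approx|t'|+|t_n|$. Hence $b(t')|t'|\lesssim K$ and
\[
  |G_n(t,t')|\,\lesssim\,\frac{|t'|+|t_n|}{|t|+|t_n|}
  \,\le\,\frac{\Lambda_n(t')}{\Lambda_n(t)}\,.
\]
So $w_n|Z_n|\lesssim|t|^{4\kappa-1}$ by \eqref{eq:basic}. This covers all
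times $t\le-T_0$ if $t_n>-T_0/2$. In the next steps $t_n\le-T_0/2$, and we
write $R=|t_n|$.

\smallskip\noindent{\bf Step 2:} $2t_n\le t\le t_n$. For
$2t_n\le t'\le t$, Lemma~\ref{lem:waves} gives
\[
  |G_n(t,t')|\lesssim1+b(t)(t-t')\,,\qquad |G_n(t,t')|\,b(t')\lesssim b(t)\,.
\]
Moreover $w_n(t)/w_n(t')\le e^{-(t-t')/\ell}$ with
$\ell=CR^{1+2\kappa}/K$. Duhamel's formula, started at time $2t_n$, yields
\begin{equation}\label{eq:step2}
  w_n|Z_n|\,\lesssim\,R^{4\kappa-1}(1+b\ell)+R^{-A}\bigl(K\ell+bK\ell^2
  +bR\ell\bigr)\,\lesssim\,R^{4\kappa-1}+\frac{b\,R^{6\kappa}}K\,.
\end{equation}
If $K>R^c$, this is $\cO(R^{6\kappa-c})$. If $K\le R^c$ and $|s|>\bar s$,
we use instead $|G_n(t,t')|\lesssim\jb{\tau'}^{1-\theta}$ and find
\[
  w_n|Z_n|\,\lesssim\,R^{4\kappa-\theta}+R^{-A}\Bigl(KR^{2-\theta}
  +R\int_{2t_n}^{t_n}\jb{\tau'}^{-\theta}\dd t'\Bigr)
  \,\lesssim\,R^{4\kappa+c-\theta}\,\le\,R^{6\kappa-c}\,.
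\]

\smallskip\noindent{\bf Step 3:} $t>t_n$. After the Orr time the propagator
is bounded and the weight decreases, so only the force on $[t_n,t]$ has to
be estimated. For $t'\ge t_n/2$ we have $b|t'|\le K$, and \eqref{eq:basic}
applies. On $[t_n,t_n/2]$, the term $b|t'|$ contributes at most
\[
  CR^{1-A}\min(K\log R,\ell)\,\lesssim\,R^{4\kappa-1/2}\,.
\]
As $R\ge|t|$, the proof is complete for $n\notin\cI$.

\smallskip\noindent{\bf Step 4:} $n\in\cI$. On $[2t_n,t_n^-]$ we have
$b\lesssim R^{-1/2}$, so that $w_n|Z_n|\lesssim R^{6\kappa-1/2}$ by
\eqref{eq:step2}. At time $t_n^-$, where $\jb\tau\approx R^{1/2}$, we
decompose
\[
  Z_n\,=\,(\Pi F)_nE_n+\tilde B\tilde E_n\,.
\]
Taking Wronskians with $\tilde E_n$ and $E_n$, we get
\[
  w_n(t_n^-)|(\Pi F)_n|\lesssim R^{6\kappa}\,,\qquad
  w_n(t_n^-)|\tilde B|\lesssim R^{d/2+6\kappa-1/2}\le R^{6\kappa-c}\,.
\]
The first bound is the desired estimate of $\Pi F$. For $t\ge t_n^-$, the
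function $(G^\flat F)_n$ is the sum of $\tilde B\tilde E_n$, where
$\tilde E_n$ is bounded, and of the response to the force on $[t_n^-,t]$.
In the weighted norm, the interval $[t_n^-,t_n]$ contributes at most
\[
  C\int_{t_n^-}^{t_n}\bigl(K\jb{\tau'}+R\bigr)R^{-A}\dd t'
  \,\lesssim\,R^{2\kappa-1/2}\,,
\]
and later times were treated in Step 3.
\end{proof}

For $m=0$, the loss in Proposition~\ref{prop:linear} would occur if the
force resonated with the free oscillation. This does not happen for
products of shearing waves.

\begin{lem}\label{lem:zonal}
One has $\|G\cN_2(\cE B,\cE B')_0\|_{1/4}\lesssim|B|_A|B'|_A$.
\end{lem}

\begin{proof}
Consider one pair $n_1,n_2\in\cI$ with $m_1=-m_2$, normalize both
amplitudes in the norm $|\cdot|_A$, and let $F_n$ be the resulting force on
$n=n_1+n_2$. Let $R=\min(|t_1|,|t_2|)$. Then $K\lesssim R^c$, and $F_n$
vanishes unless $|t|\le2R$.

If $K=0$ or $|\eta|\ge R^{1/2}$, then $b|t|\lesssim|t|^{1/2+c}$ on the
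support of $F_n$. A direct integration gives
$w_n|(GF)_n|\lesssim|t|^{c+2\kappa-1/2}\le|t|^{-1/4}$.

Otherwise $|\eta_1|\approx|\eta_2|\approx N:=|m_1|R$, and the frequency
$\sqrt\Phi\,b$ is at least of order $R^{-1/2}$. Integrating by parts in
Duhamel's formula, we bound $|(GF)_n|$ by $CR^{1/2}$ times the total
variation of $F_n$. Along $E_{n_j}$, the quantities $h$ and $V$ are bounded
and have derivative $\cO(b_j)$, hence variation $\cO(\log N)$. As
$\dot\chi=W(V_x+h)$ is bounded, $K_j\chi$ has size and variation $\cO(N)$.
Since $\kk$ is constant, the symbol of $\cM$ is an affine function of $t$
of size $\cO(N)$. The variation of $F_n$, including its initial jump, is
therefore $\cO(N\log N)|B_{n_1}B'_{n_2}|$. By \eqref{eq:product},
$w_n|(GF)_n|\lesssim N^{3/2-A}\log N\lesssim|t|^{-1/4}$.
\end{proof}

\subsection{The amplitude equation}\label{subsec33}

We look for a solution of \eqref{eq:fixed} of the form $Z=\cE B+Y$. As
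$G=\cE\Pi+G^\flat$, it suffices that
\begin{equation}\label{eq:LS}
  Y\,=\,G^\flat\cN(\cE B+Y)\,,\qquad B\,=\,\Pi\cN(\cE B+Y)\,.
\end{equation}

\begin{prop}\label{prop:reduction}
If $T_0$ is large and $|B|_A\le1$, the first equation in \eqref{eq:LS} has
a solution $Y(B)$ with $\|Y(B)\|_{c/4}\le1$. The second equation then takes
the form
\begin{equation}\label{eq:amplitude}
  B\,=\,Q(B,B)+\cR(B)\,,\qquad Q(B,B')=\Pi\cN_2(\cE B,\cE B')\,,
\end{equation}
where $\cR(0)=0$ and $|\cR(B)-\cR(B')|_2\lesssim|B-B'|_A$.
\end{prop}

\begin{proof}
We work in the unit ball of the norm $\|Y_{\ne}\|_{c/2}+\|Y_0\|_{c/4}$. By
\eqref{eq:Nbounds} and Proposition~\ref{prop:linear}, the part $m\ne0$ of
$G^\flat\cN(\cE B+Y)$ is a Lipschitz function of $(B,Y)$ in the norm
$\|\cdot\|_{c-6\kappa}$. The part $m=0$ of the force is that of
\[
  \cN_2(\cE B,\cE B)+\cN_2(2\cE B+Y_{\ne},Y_{\ne})+\cN_2(Y_0,Y_0)
  +\cN_3(\cE B+Y)\,.
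\]
The first term is handled by Lemma~\ref{lem:zonal}. The others are
Lipschitz in the norm $\|\cdot\|^*_{c/2}$, so their images under $G$ are
Lipschitz in the norm $\|\cdot\|_{c/2-2\kappa}$. In all cases we gain a
factor $T_0^{-c/8}$. The contraction principle gives $Y(B)$, which is
Lipschitz in $B$ and vanishes for $B=0$.

It follows that $\cN(\cE B+Y(B))-\cN_2(\cE B,\cE B)$ is Lipschitz in $B$
for the norm $\|\cdot\|^*_{c/4}$. We apply $\Pi$, and observe that
$|t_n|^{c/4-6\kappa}\ge|t_n|^{4\kappa}\ge|\eta|^{2\kappa}$ on $\cI$.
\end{proof}

\section{Echoes}\label{sec4}

We now study the quadratic term in \eqref{eq:amplitude}. We have
$Q(B,B')_n=\sum_{n_1+n_2=n}q(n_1,n_2)B_{n_1}B'_{n_2}$, where
\begin{equation}\label{eq:q}
  q(n_1,n_2)=\int_I\frac{[\tilde E_n,\cN_2(E_{n_1},E_{n_2})]}
  {[\tilde E_n,E_n]}\dd t\,,\qquad
  I=\bigl[\max(t_1^-,t_2^-)\,,\,\min(t_n^-,-T_0)\bigr]\,.
\end{equation}
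In this section $n,n_1,n_2\in\cI$ and $m>0$. We write $d=d(s)$ and
$d_j=d(s_j)$ for $j=1,2$.

\subsection{Upper bounds}\label{subsec41}

\begin{lem}\label{lem:upper}
If $q(n_1,n_2)\ne0$, the indices can be ordered so that
\begin{equation}\label{eq:order}
  m_1<0<m_2\,,\qquad t_1<t_2<t_n\,,\qquad |\eta_2|=N+|\eta|\le N^2\,,
  \quad\hbox{where }N=|\eta_1|\,.
\end{equation}
Moreover
\begin{equation}\label{eq:qbound}
  \sigma(t_n)K\le\sigma(t_1)K_1+\sigma(t_2)K_2\,,\qquad
  |q(n_1,n_2)|\lesssim N(N/m)^{1-d}\,.
\end{equation}
\end{lem}

\begin{proof}
The interval $I$ has positive length only if $t_n>\max(t_1,t_2)$. This
gives the first inequality in \eqref{eq:qbound}. Since
$mt_n=m_1t_1+m_2t_2$, it also forces $m_1,m_2$ to have opposite signs, say
$m_1<0<m_2$. Then $t_n-t_2=|m_1|(t_2-t_1)/m$, so that $t_1<t_2$. Finally
$\eta_1>0$, whereas $\eta_2,\eta<0$, and $|\eta_2|\le|t_2|^2\le N^2$.

On $I$ we have $|\xi_1|\le N$, $\xi_2\le m_2|t_2|^{1/2}\le N^{2/3}$, and
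$0<\xi=\xi_1+\xi_2$. Hence
\begin{equation}\label{eq:window}
  m\jb{t-t_n}\,\approx\,|\kk|\,\lesssim\,|\xi_1|+N^{2/3}\,\lesssim\,N\,.
\end{equation}
In particular $I\subset[t_n-CN/m,t_n]$. By Lemma~\ref{lem:symbol} with
$i=1$, and by Lemma~\ref{lem:waves},
\begin{equation}\label{eq:qint}
  |q|\,\lesssim\int_I\frac{|\xi_1|+N^{2/3}+|m_1|\jb{t-t_n}}
  {\jb{t-t_1}^{d_1}\jb{t-t_2}^{d_2}\jb{t-t_n}^{d}}\dd t\,.
\end{equation}
The numerator is $\cO(N)$, because $|t-t_n|\le2|t_1|$ on $I$. The bound on
$q$ follows.
\end{proof}

We next introduce the pumps. For $j\ge1$, let
\begin{equation}\label{eq:pumps}
  T_j=\lceil T_{j-1}^{1+\delta}\rceil\,,\qquad
  P_j=\bigl(M,-MT_j,(-1)^j\bigr)\,,\qquad
  \bar B_{\pm P_j}=\pm i\eps_0T_j^{\kappa+d_0-2}\,,
\end{equation}
all other components of $\bar B$ being zero. The mode $P_j\in\cI$ has Orr
time $-T_j$ and slope $\varsigma_j=(-1)^j/M$. The pumps act on the other
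waves through the linear operator
\[
  \cL B\,=\,2Q(\bar B,B)\,.
\]
A nonzero matrix element of $\cL$ will be called a {\em link}, from a
source $n'$ to a target $n=n'\pm P_j$. Its size is described by the
{\em gain}
\begin{equation}\label{eq:gain}
  \gamma(n,T)=T^{\kappa-\lambda}m^{\lambda-1}\,,\qquad
  \lambda=\lambda(n)=d\Bigl(\frac km\Bigr)+d\Bigl(\frac{|k|-1}{m+M}\Bigr)\,.
\end{equation}
We write $\gamma_n=\gamma_{-n}=\gamma(n,|\eta|)$. Distinguishing the cases
$\lambda\ge\kappa$ and $\lambda<\kappa$, we see that
\begin{equation}\label{eq:gaincomp}
  \gamma(n,T)\,\le\,\max(1,\gamma_n)\max(1,T/|\eta|)^\kappa\,,\qquad T\ge1\,.
\end{equation}

\begin{lem}\label{lem:link}
One has $Q(\bar B,\bar B)=0$. A link from $n'$ to $n=n'\pm P_j$ has size
$\cO(\eps_0\gamma(n,T_j))$, and exists only if
$|t_{n'}|\lesssim T_j\lesssim|\eta'|$. In particular, the number of links
from a given source is bounded. If $m'>M$, then necessarily $n=n'-P_j$,
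$|t_{n'}|<T_j$ and $MT_j<|\eta'|$.
\end{lem}

\begin{proof}
The first claim holds because \eqref{eq:order} implies $|m_1|\ne|m_2|$. Let
$T=T_j$, and order the pump and the source as in \eqref{eq:order}. In all
cases the slope $s'$ of the source satisfies $d+d(s')\ge\lambda(n)$.

Assume first that $n_1=-P_j$. Then $|t_{n'}|<T$ and $N=MT<|\eta'|$. By
\eqref{eq:window}, the numerator in \eqref{eq:qint} is
$\cO(\jb{t-t_1}+T^{2/3})$, hence $\cO(T^{1-d_0}\jb{t-t_1}^{d_0})$. As
$|I|\lesssim T/m$, H\"older's inequality gives
\begin{equation}\label{eq:linkq}
  |q|\,\lesssim\,T^{1-d_0}(T/m)^{1-d-d(s')}\,.
\end{equation}
Assume next that $n_2=P_j$. Then $m,|m'|<M$ and
$T<|t_{n'}|\le|\eta'|<MT$, and \eqref{eq:linkq} follows directly from
\eqref{eq:qint}. We conclude by multiplying \eqref{eq:linkq} by
$|\bar B_{P_j}|$. The number of links is bounded because
$|\eta'|\le|t_{n'}|^{1+c}$ and $T_{j+1}\ge T_j^{1+\delta}$.
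\end{proof}

\subsection{A lower bound}\label{subsec42}

The next lemma shows that \eqref{eq:linkq} is sharp. Its proof also shows
that the leading term vanishes when the three waves have the same slope.
This is why the construction has to be fully three-dimensional.

\begin{lem}\label{lem:lower}
Let $T=T_j$, $n_1=-P_j$, $n_2=n+P_j$, and $\rho=(t_n+T)/T$. Assume that
\[
  |s|\le6/M\,,\qquad s\ne\varsigma_j\,,\qquad m\le T^{2\kappa}\,,\qquad
  \rho\ge T^{-\kappa}\,,\qquad T/m\ge T_0^{1+\delta/2}\,.
\]
If $M$ and $T_0$ are large enough, the link $g$ from $n+P_j$ to $n$
satisfies
\[
  |g|\,\gtrsim\,\eps_0\,|s-\varsigma_j|\,\rho^2\,T^{\kappa-1}
  (T/m)^{1-d-d_2}\,.
\]
\end{lem}

\begin{proof}
{\bf Step 1.} We first compute the integrand of \eqref{eq:q}. Let
$(h,\chi,V,\phi)$ be the fields associated with $E_{n_1}+E_{n_2}$ by the
linear relations, and let $a=V'+he_x$. Tildes denote the fields associated
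with $\tilde E_n$, placed in the mode $n_3=-n$. Thus
\begin{equation}\label{eq:linrel}
  Wh\,e_x-\chi e_y=V-\nabla\phi\,,\qquad \chi=\partial_y\phi-V_y\,,\qquad
  \nabla'\phi=a-fh\,e_x\,,
\end{equation}
and similarly with tildes. All products below are averaged over the box.
By \eqref{eq:F}, the quadratic force satisfies
\[
  [\tilde E_n,F_n]\,=\,\tilde\chi F^h-\tilde hF^\chi
  \,=\,-(\tilde V-\nabla\tilde\phi)\cdot\cM(h,V)
  -\tilde\chi\,a\cdot\nabla'h+\tilde h\,a\cdot\nabla'\chi\,.
\]
Since $\div\cM(h,V)=\partial_y(a\cdot\nabla'h)-\nabla'\!\cdot(a\,\partial_yh)$,
the first term on the right equals
\[
  V_y\tilde V\cdot\nabla h+\partial_y\tilde\phi\,a\cdot\nabla'h
  -\partial_yh\,a\cdot\nabla'\tilde\phi\,.
\]
We now eliminate $\chi,\tilde\chi,\phi,\tilde\phi$ using
\eqref{eq:linrel}. The two terms that contain $f$ cancel, and we are left
with
\begin{equation}\label{eq:trilinear}
  [\tilde E_n,F_n]\,=\,-\partial_yh\,a\cdot\tilde a-\tfrac12\partial_y\tilde h
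  \,a\cdot a+\bigl\{V_y\tilde V\cdot\nabla h+\tilde V_y\,a\cdot\nabla'h
  -\tilde h\,a\cdot\nabla'V_y\bigr\}\,.
\end{equation}

\smallskip\noindent{\bf Step 2.} Let $\ell=t_n-t_2=M\rho T/(m+M)$. On
$[t_2,t_n]$, each of the three waves is in the regime \eqref{eq:Hasym},
except near its Orr time. By \eqref{eq:V}, each of them satisfies
$V_y=\cO(|\tau|^{-1})$ and $a=h\,\fa(s)+\cO(|\tau|^{-1/2})$, where
\[
  \fa(s)=\frac{\bigl(1-d(s)+fs^2\,,\,-s(W+d(s))\bigr)}{1+s^2}
  =\bigl(1-W^2s^2+\cO(s^4)\,,\,-Ws+\cO(s^3)\bigr)\,.
\]
All wave vectors are $\cO(T)$ on $I$, and every term in the braces of
\eqref{eq:trilinear} contains a factor $V_y$ or $\tilde V_y$. The shifts
from $t_2^-,t_n^-$ to $t_2,t_n$ are at most $T^{1/2}$. Up to a factor of
modulus $\approx1$ and an error $\cO(T^{3/2})$, the coefficient $q$ is
therefore equal to
\begin{equation}\label{eq:model}
  \int_{t_2}^{\min(t_n,-T_0)}\frac{\xi_1\,\fa_2\cdot\fa_3+\xi_2\,\fa_3\cdot\fa_1
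  +\xi_3\,\fa_1\cdot\fa_2}{(t-t_1)^{d_0}(t-t_2)^{d_2}(t_n-t)^{d}}\dd t\,,
\end{equation}
where $\fa_l=\fa(s_l)$, $s_1=\varsigma_j$ and $s_3=s$.

\smallskip\noindent{\bf Step 3.} As $\xi_1+\xi_2+\xi_3=0$, the numerator in
\eqref{eq:model} is
$\xi_2\,\fa_3\cdot(\fa_1-\fa_2)+\xi_3\,\fa_2\cdot(\fa_1-\fa_3)$. All slopes
are at most $6/M$ in modulus, so that
\[
  \fa_3\cdot(\fa_1-\fa_2)=W^2(s_1-s_2)\bigl(s_3-s_1-s_2+\cO(M^{-3})\bigr)\,,
\]
and likewise with $2$ and $3$ exchanged. In this step the constants in
$\cO(M^{-l})$ depend only on $f$. Let $e=m(s-s_1)=m_2(s_2-s_1)$ and write
$t=t_2+\ell\vartheta$. Then $\xi_2(s_1-s_2)=e\ell\vartheta$ and
$\xi_3(s_1-s_3)=e\ell(1-\vartheta)$, so the numerator equals
\[
  W^2e\ell\,\bigl(-s_1+(2\vartheta-1)(s-s_2)+\cO(M^{-3})\bigr)\,.
\]
The inverse of the denominator is $(\rho T)^{-d_0}\ell^{-d-d_2}$ times a
function that lies between $1$ and $\vartheta^{-d_0-d_2}(1-\vartheta)^{-d}$.
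That function is $1+\cO(M^{-2})$ in $L^1(0,1)$. The integral over the whole
interval $[t_2,t_n]$ is thus
\begin{equation}\label{eq:main}
  W^2e\,\ell^{2-d-d_2}(\rho T)^{-d_0}\bigl(-s_1+\cO(M^{-3})\bigr)\,.
\end{equation}
We fix $M$ so large that the last factor has modulus at least $1/(2M)$.

Now $|e|\ge1/M$, $\ell\gtrsim T^{1-3\kappa}$ and $d,d_2\le3\kappa$. So
\eqref{eq:main} is at least of order $T^{2-13\kappa}$, which dominates
$T^{3/2}$. If $t_n>-T_0$, then $\ell\approx T/m\ge T_0^{1+\delta/2}$, and
the part of $[t_2,t_n]$ that is missing in \eqref{eq:model} causes a
relative error $o(1)$ as $T_0\to\infty$. The lemma follows, since
$\ell\approx\rho T/m$ and $|g|=2\eps_0T^{\kappa+d_0-2}|q|$.
\end{proof}

\section{The cascade}\label{sec5}

\subsection{A right inverse for the linearized amplitude equation}
\label{subsec51}

The operator $\cL$ is not small, but $1-\cL$ has a right inverse. Where the
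gain is small we invert the identity. Where it is large we invert $\cL$,
which sends the error into the past. We set
\[
  \mu=2-\frac\kappa4\,,\qquad \mu'=\mu+8\delta\,,\qquad
  |B|_*=\sum_{n\in\cI}e^{\sigma(t_n)K}\frac{|\eta|^{\mu'}}{\max(1,\gamma_n)}
  \,|B_n|\,.
\]

\begin{prop}\label{prop:inverse}
If $\eps_0$ is small enough, and $T_0$ is large enough depending on
$\eps_0$, there is a linear operator $\cS$ such that $(1-\cL)\cS B=B$ and
$|\cS B|_\mu\lesssim\eps_0^{-1}|B|_*$.
\end{prop}

\begin{proof}
For $n\in\cI$ with $m>0$, let $\ee_n$ be the family with entries $\pm i$ at
$\pm n$. We construct $\cS_0\ee_n$ such that
\begin{equation}\label{eq:approxinv}
  |\cS_0\ee_n|_\mu\lesssim\eps_0^{-1}|\ee_n|_*\,,\qquad
  |(1-\cL)\cS_0\ee_n-\ee_n|_*\le\tfrac12|\ee_n|_*\,.
\end{equation}
Our norms are of $\ell^1$ type, and by Lemma~\ref{lem:link} each component
of $\cL B$ is continuous for $|\cdot|_\mu$. So $\cS_0$ extends by
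linearity, and a Neumann series gives $\cS$.

\smallskip\noindent{\bf Step 1: small gain.} Consider a link from $n'$ to
$n$. By Lemma~\ref{lem:link} we have $\max(|\eta|,T_j)\lesssim|\eta'|$, and
\eqref{eq:gaincomp} gives
\[
  \frac{|\eta|^{\mu'}\gamma(n,T_j)}{\max(1,\gamma_n)}\,\lesssim\,
  |\eta'|^{\mu'}\,.
\]
Using also \eqref{eq:qbound}, we get
$|\cL\ee_{n'}|_*\lesssim\eps_0|\ee_{n'}|_{\mu'}$. If $\gamma_{n'}<1$, then
$|\ee_{n'}|_{\mu'}=|\ee_{n'}|_*$, and we take $\cS_0\ee_{n'}=\ee_{n'}$.
This satisfies \eqref{eq:approxinv} if $\eps_0$ is small, and we now fix
$\eps_0$.

\smallskip\noindent{\bf Step 2: large gain, choice of the pump.} From now
on $\gamma_n\ge1$, that is, $|\eta|^{\kappa-\lambda}\ge m^{1-\lambda}$.
This implies
\begin{equation}\label{eq:control}
  \lambda\le\kappa\,,\qquad |s|\le5/M\,,\qquad
  m\le|\eta|^\kappa\le|t_n|^{2\kappa}\,.
\end{equation}
Let $j\ge1$ be the smallest index such that $T_j\ge|\eta|^{1+\delta}$ and
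$(-1)^jk\le0$. We write $T=T_j$, $P=P_j$, $\varsigma=\varsigma_j$ and
$L=\lceil\log T\rceil$. Then $T\le|\eta|^{1+4\delta}$ and
$1/M\le|s-\varsigma|\le6/M$. Moreover
\begin{equation}\label{eq:diverge}
  \gamma(n,T)\,\ge\,|\eta|^{\delta(\kappa-\lambda)}\gamma_n\,,\qquad
  \hbox{and}\qquad |\eta|^{\delta(\kappa-\lambda)}\to\infty
  \quad\hbox{as }T_0\to\infty\,,
\end{equation}
uniformly in $n$. Indeed, the last quantity is at least $m^{\delta/2}$. If
$m$ is bounded there are finitely many pairs $(m,k)$, and $\lambda<\kappa$
for each of them: this follows from $\gamma_n\ge1$ if $m\ge2$, and from
$k=0$ if $m=1$. In what follows, $o(1)$ refers to the limit $T_0\to\infty$
and is uniform in $n$.

For $0\le l\le L$, let $\Sigma_l$ be the set of modes obtained from $n+lP$
by subtracting at most $l$ pumps $P_i$ with $i<j$. If $n'\in\Sigma_l$, then
$m\le m'\le m+ML$. Since $T/m=|t_n|T/|\eta|$, we deduce that
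\[
  m'\le T^{2\kappa}\,,\qquad T/m'\ge T_0^{1+\delta/2}\,.
\]
If $l\ge1$ we also have $T\le-\eta'\le(l+1)MT$. Hence $|t_{n'}|\ge T/m'$,
and $n'\in\cI$ as soon as $|s'|\le6/M$.

For $n'\in\Sigma_l$ with $l<L$, we write
\[
  \cL\ee_{n'+P}\,=\,g(n')\,\ee_{n'}+\cL'\ee_{n'+P}\,.
\]
By the last claim of Lemma~\ref{lem:link}, $\cL'$ consists of links to
modes $n'+P-P_i$ with $i<j$ and $T_i>T/(m'+M)$. We define
\[
  \cU\ee_{n'}=-\frac{\ee_{n'+P}}{g(n')}\,,\qquad
  \cV\ee_{n'}=\frac{(1-\cL')\ee_{n'+P}}{g(n')}\,,\qquad
  \cS_0\ee_n=\sum_{l=0}^{L-1}\cU\cV^l\ee_n\,.
\]
Then $\cV^l\ee_n$ is supported in $\pm\Sigma_l$. As $(1-\cL)\cU=1-\cV$, we
have $(1-\cL)\cS_0\ee_n=\ee_n-\cV^L\ee_n$. We claim that these expressions
are well defined and that, in the unweighted $\ell^1$ norm,
\begin{equation}\label{eq:claim}
  \|\cU\cV^l\ee_n\|_{\ell^1}\lesssim\frac{o(1)^l}{\eps_0\gamma_n}
  \quad(0\le l<L)\,,\qquad \|\cV^L\ee_n\|_{\ell^1}\lesssim o(1)^L\,.
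\end{equation}

\smallskip\noindent{\bf Step 3: proof of \eqref{eq:claim} if
$m\le T^{\delta/4}$.} Here $T/(m'+M)>T_{j-1}$, so $\cL'=0$ and only the
modes $n^l=n+lP$ occur. With obvious notation,
\[
  m^l=m+lM\,,\qquad s^l-\varsigma=(s-\varsigma)\frac m{m^l}\,,\qquad
  \rho^l=\frac{t_n+T}T\,\frac m{m^l}\ge\frac m{2m^l}\,.
\]
Lemma~\ref{lem:lower} applies and gives
\[
  |g(n^l)|\,\gtrsim\,\eps_0\Bigl(\frac m{m^l}\Bigr)^3T^{\kappa-1}
  \Bigl(\frac T{m^l}\Bigr)^{1-\lambda^l}\,,\qquad
  \lambda^l=d(s^l)+d(s^{l+1})\,.
\]
By the choice of the sign of the pump, $\lambda^0=\lambda$. Thus
$|g(n)|\gtrsim\eps_0\gamma(n,T)\ge\eps_0\gamma_n$.

If $\lambda^l\le\kappa/2$, then
$|g(n^l)|\gtrsim\eps_0L^{-4}T^{\kappa/2-\delta/4}$. Suppose instead that
$\lambda^l>\kappa/2=10d_0$. The slopes move monotonically from $s$ towards
$\varsigma$, so $s^l$ must have the sign of $s$, with $|s^l|>1/M$. It
follows that $m^l\le3m$. It also follows that $l<|k|$, whence
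$\lambda^l\le\lambda$. So $|g(n^l)|\gtrsim\eps_0\gamma(n,T)$. In view of
\eqref{eq:diverge}, $1/g(n^l)=o(1)$ in both cases, and \eqref{eq:claim}
follows.

\smallskip\noindent{\bf Step 4: proof of \eqref{eq:claim} if
$m>T^{\delta/4}$.} For all modes in $\Sigma_l$ we now have $m'\approx m$,
$s'=s+\cO(L/m)$ and $|t_{n'}|=o(T)$. Since $T^{\cO(L/m)}\approx1$,
Lemmas~\ref{lem:lower} and~\ref{lem:link} give
\[
  |g(n')|\gtrsim\eps_0\gamma(n,T)\,,\qquad
  \|\cL'\ee_{n'+P}\|_{\ell^1}\lesssim\eps_0\gamma(n,T_{j-1})
  =\eps_0\gamma(n,T)\Bigl(\frac{T_{j-1}}T\Bigr)^{\kappa-\lambda}\,.
\]
The inequality $|\eta|^{\kappa-\lambda}\ge m^{1-\lambda}$ shows that
$\kappa-\lambda\ge\delta/8$, so the last factor is $o(1)$. Together with
\eqref{eq:diverge}, this proves \eqref{eq:claim}.

\smallskip\noindent{\bf Step 5.} By \eqref{eq:control} we have
$(2-\sigma(t_n))K\lesssim1$. Hence, for $n'\in\Sigma_l$,
\[
  e^{\sigma(t_{n'})K'}\le e^{2K'}\lesssim C^le^{\sigma(t_n)K}\,,\qquad
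  |\eta'|\lesssim(l+1)T\,.
\]
From \eqref{eq:claim} and $T^\mu\le|\eta|^{\mu'}$, we conclude that
\[
  |\cS_0\ee_n|_\mu\lesssim\frac{e^{\sigma(t_n)K}T^\mu}{\eps_0\gamma_n}
  \lesssim\frac{|\ee_n|_*}{\eps_0}\,,\qquad
  |\cV^L\ee_n|_*\lesssim e^{\sigma(t_n)K}T^2o(1)^L=o(1)|\ee_n|_*\,.
\]
This is \eqref{eq:approxinv}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main2}}\label{subsec52}

We look for a solution of \eqref{eq:amplitude} of the form $B=\bar B+B'$,
where $|B'|_\mu\le1/2$. Note that $|\bar B|_A=o(1)$ and $A<\mu$, so that
$|B|_A\le1$. Since $Q(\bar B,\bar B)=0$, it suffices to solve
\begin{equation}\label{eq:final}
  B'\,=\,\cS\bigl(-\bar B+Q(B',B')+\cR(\bar B+B')\bigr)\,.
\end{equation}
We estimate the three terms in the norm $|\cdot|_*$, recalling that
$d_0=0.05\kappa$ and $\mu'=2-0.17\kappa$.

First, $\lambda(P_j)=d_0$, so that $\gamma_{P_j}\approx T_j^{\kappa-d_0}$
and
\[
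  |\bar B|_*\,\lesssim\,\sum_{j\ge1}T_j^{\mu'+2d_0-2}
  \,=\,\sum_{j\ge1}T_j^{-0.07\kappa}\,=\,o(1)\,.
\]
Next, $|\cdot|_*\lesssim T_0^{\mu'-2}|\cdot|_2$. By
Proposition~\ref{prop:reduction}, the term $\cR(\bar B+B')$ has size and
Lipschitz constant $o(1)$.

Finally, consider a triple as in \eqref{eq:order}. Since
$\lambda\le2d+d_0$ and $m\le N$, estimate \eqref{eq:qbound} implies
\[
  |q|\,\lesssim\,N^{3/2+d_0/2}(N/m)^{(1-\lambda)/2}
  \,=\,N^{2-\kappa/2+d_0/2}\,\gamma(n,N)^{1/2}\,.
\]
Using \eqref{eq:gaincomp} and $\max(|\eta|,N)\le|\eta_2|\le N^2$, we obtain
\[
  \frac{|\eta|^{\mu'}|q|}{\max(1,\gamma_n)\,|\eta_1|^\mu|\eta_2|^\mu}
  \,\lesssim\,|\eta_2|^{8\delta}N^{2-\kappa/2+d_0/2-\mu}
  \,\le\,N^{-0.065\kappa}\,.
\]
With the first inequality in \eqref{eq:qbound}, this gives
$|Q(B',B'')|_*\le o(1)|B'|_\mu|B''|_\mu$.

For $T_0$ large, the right-hand side of \eqref{eq:final} is therefore a
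contraction of the ball $|B'|_\mu\le1/2$. We obtain a solution $B$ of
\eqref{eq:amplitude}, and $Z=\cE B+Y(B)$ solves \eqref{eq:fixed} with
$\|Z\|_0+\|u\|_0\lesssim1$. As $|\bar B|_\mu=\infty$ whereas
$|B'|_\mu<\infty$, we have $B\ne0$. Since $B=\Pi\cN(Z)$, it follows that
$Z\ne0$.

By \eqref{eq:fixed}, each $Z_n$ is continuous in time, and so is each
$u_n$. Since $|\kk|\le2\Lambda_n$ and $\Lambda_n\ge|t|$, the Fourier series
of $h$ and $u$ converge in $C_tC^{1,\alpha}$, and
\[
  \|(h,u)(t)\|_{L^\infty}\lesssim|t|^{-A}\,,\qquad
  \|(h,u)(t)\|_{C^{1,\alpha}}\lesssim|t|^{1+\alpha-A}\,.
\]
The bound $K|\chi_n|\lesssim|\kk||Z_n|$ shows that the series of
$\nabla'\chi$ converges absolutely. We define the coefficients $\chi_n$
with $K=0$ by integrating \eqref{eq:evol} from time $-T_0$. Then the series
of $\chi$ and $\nabla\phi$ converge absolutely as well. By
Lemma~\ref{lem:Clebsch}, $v=u\circ X^{-1}$ solves \eqref{eq:Euler}, and it
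satisfies the stated bounds because $A\ge\beta$.

Suppose that $v\equiv0$. Then $u=0$, and $h$ is constant along the
characteristics of \eqref{eq:evol}. As $h\to0$ when $t\to-\infty$, we get
$h=0$. Moreover $V=0$ by \eqref{eq:u}, so $Z=0$ by \eqref{eq:V}. This is a
contradiction. \qed

\subsection{Proof of Theorem~\ref{thm:main1}}\label{subsec53}

Let $v$ be the odd solution just constructed. Fix $t_*$ such that
$2\delta_*:=\|v(t_*)\|_{L^2}>0$. Given $\eps>0$, choose an integer
$t_0<t_*$ such that $\|v(t_0)\|_{C^{1,\alpha}}\le\eps$, and let $v_0$ be
the convolution of $v(t_0)$ with an even nonnegative mollifier. Then $v_0$
is smooth, odd and periodic, and $\|v_0\|_{C^{1,\alpha}}\le\eps$. Let
$\bar v$ be the local smooth solution with viscosity $\nu\ge0$ such that
$\bar v(t_0)=v_0$. Its vorticity satisfies
\[
  \partial_t\omega+(ye_x+\bar v)\cdot\nabla\omega-\nu\Delta\omega
  \,=\,\omega\cdot\nabla\bar v+\omega_ye_x+W\partial_z\bar v\,.
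\]
Consider the largest subinterval of $[t_0,t_*]$, starting at $t_0$, on
which $\|\nabla(\bar v-v)\|_{L^\infty}\le1$. On that interval the standard
H\"older estimate for transport-diffusion equations, the Schauder bound
$\|\bar v\|_{C^{1,\alpha}}\le C\|\omega\|_{C^\alpha}$, and Gronwall's lemma
control $\|\bar v\|_{C^{1,\alpha}}$, uniformly in $\nu$ and in the
mollifier. In addition,
\[
  \frac{\D}{\D t}\|\bar v-v\|_{L^2}^2\,\le\,C\|\bar v-v\|_{L^2}^2
  +\nu\|\nabla v\|_{L^2}^2\,.
\]
If $\nu$ and the mollification scale are small enough, we deduce that
$\|\bar v-v\|_{L^2}\le\delta_*$ and, by interpolation, that
$\|\nabla(\bar v-v)\|_{L^\infty}\le1/2$. A smooth solution can be continued
as long as its gradient is bounded. So $\bar v$ is smooth on $[t_0,t_*]$,
and $\|\bar v(t_*)\|_{L^2}\ge\delta_*$. It remains to translate time by the
integer $t_0$, which preserves shear-periodicity. \qed

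\section{Appendix}\label{appendix}

\subsection{Proof of Lemma~\ref{lem:waves}}\label{subsec61}

The points $\tau=\pm\infty$ are regular singular points of
\eqref{eq:Legendre}. For $0\le d\le1/4$, the Frobenius solutions are
$|\tau|^{-d}$ and $|\tau|^{d-1}$ times convergent power series in
$\tau^{-2}$, and they depend continuously on $d$. Let $H$ be the solution
such that $H\sim|\tau|^{d-1}$ as $\tau\to-\infty$. Expanding $H$ in the
Frobenius basis at $+\infty$ gives the asymptotics in \eqref{eq:Hasym} and
the bounds on $E_n$. Moreover $[\tilde E_n,E_n]=2(m/K)H(0)H'(0)$. For $s=0$
we have $H=\pi/2+\arctan\tau$, so that $H_\infty=2H(0)H'(0)=\pi$. Part 2)
follows by continuity if $\bar s$ is small.

For $|s|\le\bar s$, we expand a solution in the basis $E_n,\tilde E_n$ and
find
\[
  |G_n(t,t')|\,\lesssim\,\jb{\tau'}\bigl(|\tilde E_n(t')||E_n(t)|
  +|E_n(t')||\tilde E_n(t)|\bigr)\,.
\]
This is $\cO(\jb{\tau'}/\jb\tau)$ if $\tau'\le\tau\le0$, and $\cO(1)$ if
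$0\le\tau'\le\tau$. The remaining case follows by composition.

Assume now that $|s|>\bar s$, and consider a real solution. We write
\[
  \bigl(\sqrt\Phi\,kh/K\,,\,b\zeta\bigr)=\varrho\,(\cos\psi,\sin\psi)\,,
\]
so that $\varrho\approx|Z|$. In the variable $r$ defined by
$\tau=\sinh r$, and with $\varpi=\sqrt\Phi\,s$, we have
\[
  \partial_r\log\varrho=-\tanh r\,\sin^2\psi\,,\qquad
  \partial_r\psi=-\varpi-\tanh r\,\sin\psi\cos\psi\,.
\]
Thus $\varrho$ is nonincreasing for $r\ge0$, and
$\partial_r\log\varrho\le1-\cos^2\psi$ everywhere.

Let $\varpi_0=\sqrt\Phi\,\bar s<1/2$. In the set where
$|\cos\psi|\le\varpi_0/8$, the angle moves in a fixed direction at speed at
least $|\varpi|/2$. Each passage through that set therefore lasts less than
$0.6\,\varpi_0/|\varpi|$. Two successive passages are separated by a time
at least $2/(|\varpi|+1)\ge\varpi_0/|\varpi|$. Hence
$\int\cos^2\psi\dd r\ge\theta$ on every interval of length one, for some
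$\theta>0$ depending only on $\varpi_0$. Since
$\jb\tau=\cosh r\approx e^{|r|}$, part 1) follows. \qed

\subsection{The stability properties of Remark~\ref{rem:stable}}
\label{subsec62}

For a Fourier mode of the linearized equation with $K\ne0$, the quantity
\[
  \frac fW\,\frac{|kv_x-mv_z|^2}{K^2}+\frac{|v_y|^2}{b^2}
\]
is equivalent to $|v|^2$, and its time derivative is
$2(\dot b/b)|v_y|^2/b^2$. As $b$ has at most one maximum,
$|v(t)|\lesssim|v(0)|/b(0)\le|\kk(0)||v(0)|$. The modes with $K=0$ remain
bounded. This gives the linear estimate.

If $v$ solves \eqref{eq:Euler} and does not depend on $z$, then $v_z$ and
the vertical vorticity are transported, while the mean velocity performs a
bounded oscillation. The estimate follows from Poincar\'e's inequality,
whose constant is periodic in time. If $v$ does not depend on $x$, the
integral of $(f/W)v_x^2+v_y^2+v_z^2$ is conserved.

\end{document}
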